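\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\A}{\mathcal{A}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\AS}{\AA^{\mathrm{S}}}
\newcommand{\Ah}{\AA^{\hbar}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\HN}{\mathcal{H}_N}
\newcommand{\Xr}{X_{\mathrm{reg}}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
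\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Quantization of Singular Varieties]{Geometric Quantization and\\
Formal Deformation Quantization\\ of Singular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using resolutions that are uniformly exact at the scale $\sqrt\hbar$, I extend
the correspondence between geometric and formal quantization to projective
varieties with arbitrary singularities. I compute the class of the resulting
formal deformation, determine exactly when two twisting line bundles give
equivalent deformations, and prove that the algebra being deformed is
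commutative if and only if the variety is smooth.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
A compact K\"ahler manifold $M$ with a prequantum line bundle $L$ can be
quantized in two ways. Geometric quantization turns functions into matrices.
These act on the holomorphic sections of $L_0\otimes L^N$, where $L_0$ is an
auxiliary line bundle and $N=\hbar^{-1}$. Deformation quantization keeps the
functions and replaces their product by a power series in $\hbar$. Both are
built around Dirac's rule,
\begin{equation}
[f,g]=-i\hbar\,\{f,g\}+o(\hbar).
\label{dirac}
\end{equation}
The second construction can be obtained from the first by asymptotic expansion
\cite{bms,gui}. Hawkins \cite{haw} determined which deformation quantization
arises. By comparing two index theorems, he showed that its classifying class is
\begin{equation}
\frac{[\omega]}{2\pi\hbar}+c_1(L_0)+\tfrac12c_1(TM).
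\label{hawkins}
\end{equation}

Karabegov and Schlichenmaier \cite{k-s} later identified the product itself.
The expansion has also been extended to symplectic manifolds and to orbifolds
with orbifold metrics \cite{m-m2}, and, under spectral gap conditions, to
noncompact manifolds \cite{h-m,ilmm}. All of these expansions take place where
the geometry is locally that of a manifold or of a finite quotient of one.

The matrices, however, make sense for any projective variety, and
Schlichenmaier \cite{sch} proposed singular varieties as phase spaces. Finski
\cite{fin} has proven asymptotic multiplicativity in great generality, but in
normalized Schatten norms, which do not detect the states concentrated at a
singularity. The recent proofs of the Arveson--Douglas conjecture
\cite{b-d,dft1,dft2} do control commutators at singular points. They use a
different inner product, the quotient inner product from the ambient space, and
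are concerned with essential normality rather than formal deformations.

In this paper I remove the hypothesis of smoothness from the correspondence.
Hawkins' construction turns out to give a formal deformation $\Ah$ for every
variety $X$, and Theorem~\ref{main} describes it. Its class is given by
\eqref{hawkins}, read in homology, with $\frac12c_1(TM)$ replaced by a
component of the Todd class of Baum, Fulton and MacPherson. Two choices of
$L_0$ give equivalent deformations exactly when their real Chern classes agree
on $X$. Finally, $\Ah/\hbar$ is commutative exactly when $X$ is smooth.

The last two statements are the main point. The class over the regular part
could also be extracted from the known local results, but it does not determine
$\Ah$. On a reducible variety, neither does the whole of the index theory. As
for commutativity, one might have hoped for an ordinary star product on $X$, or
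at least on a resolution of $X$. This fails at every singular point. Double
commutators there have order exactly $\hbar^{3/2}$ rather than $\hbar^2$, and
no correction of size $o(\hbar^{1/2})$ to the quantization maps repairs this.

I only classify the deformations that come from geometric quantization, with
$X$ and $L$ fixed. I do not claim a classification of all formal deformations
of a singular space. Sections \ref{geometric} and \ref{resolutions} are
analytic preparation.

\section{Geometric Quantization}
\label{geometric}
By a \emph{variety} I mean a compact, reduced complex space $X$ of pure
dimension $n\geq1$. It need not be irreducible or normal. A function on $X$ is
smooth if it extends smoothly under local embeddings. Let $L$ be a Hermitian
holomorphic line bundle whose local holomorphic frames have squared norm
$e^{-\phi}$, where $\phi$ is the restriction of a smooth, strictly
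plurisubharmonic function. Put $\omega=i\partial\db\phi$ and
$[\omega]=2\pi c_1(L)$. By Grauert's criterion $L$ is ample. Distances will be
measured in a projective embedding.

Let $L_0$ be a holomorphic line bundle with a smooth metric, and let
$L_N=L_0\otimes L^N$. The measure $\omega^n/n!$ on the regular part $\Xr$
defines $L^2(X,L_N)$. Let $\Pi_N$ be the orthogonal projection onto
$\HN=H^0(X,L_N)$. The Toeplitz operator of a bounded function is
\[
T_N(f)=\Pi_Nf\Pi_N\in\A_N=\End\HN .
\]
The Laplacian of a smooth function is bounded on $\Xr$, so the geometric
quantization maps $T_N(f+\Delta f/2N)$ differ from these by $O(N^{-1})$.

I will usually drop the subscript $N$. A sequence of operators is
\emph{negligible} if its norm is $O(N^{-k})$ for every $k$, and $a\approx b$
means that $a-b$ is negligible. The letters $c$ and $C$ denote positive
constants independent of $N$. The basic estimate, proven in
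Sec.~\ref{resolutions}, is this.

\begin{theorem}\label{approx}
For $N$ sufficiently large, $X$ has a finite open cover $\{U_\alpha\}$ of
multiplicity at most $C$, by sets of diameter at most $CN^{-1/2}$, with the
following property. If $u\in L^2(X,L_N)$, and $u_\alpha$ is any holomorphic
section of $L_N$ over $U_\alpha$, then
\[
\norm{u-\Pi u}^2\leq C\sum_\alpha\norm{u-u_\alpha}^2_{L^2(U_\alpha)} .
\]
\end{theorem}

\begin{corollary}\label{local}\leavevmode
\begin{enumerate}
\item[(i)] For smooth $f,g$, we have $(1-\Pi)f\Pi=O(N^{-1/2})$ and
$T(f)T(g)=T(fg)+O(N^{-1})$. Likewise $(1-\Pi')v\Pi=O(N^{-1/2})$, if $\Pi'$ is
constructed from $L_0'$ and $v$ is a smooth section of $L_0'\otimes L_0^{-1}$.
\item[(ii)] If $u$ is holomorphic on the $t$-neighborhood of a compact set $K$,
then $\norm{1_K(u-\Pi u)}\leq Ce^{-ct\sqrt N}\norm u$.
\item[(iii)] Suppose that two sets of data $(X,L,L_0)$ and $(X',L',L_0')$ are
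identified over an open set $\Omega$, and that $K\subset\Omega$ is compact.
Then $1_K\Pi'1_\Omega\Pi\approx1_K\Pi$ and $1_K\Pi1_K\approx1_K\Pi'1_K$.
\item[(iv)] For continuous $f$, $\norm{T_N(f)}\to\sup|f|$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), apply the theorem to $fs$ or $vs$, with $s\in\HN$. On each $U_\alpha$
the multiplier is within $O(N^{-1/2})$ of a holomorphic one. Then use
$T(fg)-T(f)T(g)=\Pi f(1-\Pi)g\Pi$.

For (ii), let $P_\alpha$ project onto the closure of the square-integrable
holomorphic sections over $U_\alpha$, extended by zero. Put
$H=\sum_\alpha(1_{U_\alpha}-P_\alpha)$. Then $H\Pi=0$ and
$C^{-1}(1-\Pi)\leq H\leq C$, so
\begin{equation}
\norm{(1-H/C)^k-\Pi}\leq e^{-ck}.
\label{gap}
\end{equation}
The operator $H$ moves supports by at most $CN^{-1/2}$, and its $\alpha$ term
kills $u$ if $u$ is holomorphic on $U_\alpha$. Hence $(1-H/C)^ku=u$ on $K$ for
$k<t\sqrt N/C$.

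The first relation in (iii) is (ii) for $\Pi'$. Multiply it on the right by
$1_K$, and compare with the adjoint of the same relation with the data
exchanged. This gives the second.

For (iv), fix $x\in X$. Choose a local embedding $z$ centered at $x$, and a
frame of $L$, such that $\phi=|z|^2+O(|z|^3)$. Choose a frame of $L_0$, so that
sections become functions. Let $\chi$ be a cutoff with small support, equal to
$1$ near $x$. For a holomorphic germ $h$, the section $\chi h$ is holomorphic
near $x$ and exponentially small elsewhere. Theorem~\ref{approx} gives
\begin{equation}
\norm{(1-\Pi)\chi h}=O(e^{-cN}).
\label{peak}
\end{equation}
So the normalized sections $\Pi\chi/\norm{\Pi\chi}$ concentrate at $x$, and
$\liminf\norm{T(f)}\geq|f(x)|$. The opposite bound is immediate.
\end{proof}

Just as for a manifold, $\AA=T[\C(X)]+\bigoplus_N\A_N$ is therefore a
$\mathrm C^*$-algebra. It has a symbol homomorphism $\Po:\AA\to\C(X)$, with
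$\Po[T(f)]=f$ and with kernel $\bigoplus_N\A_N$. Let $\tr_N$ be the trace of
the $N$'th component.

Let $\Td X\in H_{\mathrm{even}}(X;\R)$ be the Todd class of \cite{bfm}, and
$\Td_{n-1}X$ its component of degree $2n-2$. It can be computed as follows.
Embed $X$ in a projective space $\PP$, and resolve $L_0$ by a complex $E$ of
vector bundles on $\PP$. This defines $[E]\in K^0(\PP,\PP\smallsetminus X)$, and
\begin{equation}
e^{c_1(L_0)}\cap\Td X=(\ch[E]\cdot\td T\PP)\cap[\PP].
\label{bfm}
\end{equation}
Over $\Xr$, the class $\Td X$ is Poincar\'e dual to $\td T\Xr$.

The next theorem is also proven in Sec.~\ref{resolutions}. For manifolds it is
Theorem~1 of \cite{haw}; compare also the index theorem of \cite{dty}.

\begin{theorem}\label{GQindex}
If $\tilde e$ is an idempotent matrix over $\AA$ and $e=\Po(\tilde e)$, then
for $N$ sufficiently large,
\[
\tr_N\tilde e=\bigl\langle\ch e\cdot e^{c_1(L_0)+N[\omega]/2\pi},\Td X\bigr\rangle .
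\]
\end{theorem}

\section{Uniform Resolutions}
\label{resolutions}
The method is H\"ormander's cohomology with bounds \cite[\S7.6]{hor}, carried
out at the scale $N^{-1/2}$. The bounds are uniform because all magnifications
of $X$ belong to one compact family. Hilbert schemes appear in the work on the
Arveson--Douglas conjecture \cite{dft2}. For the inner product of $L^2(X)$ the
limits must be reduced, so I use the branchvarieties of Alexeev and Knutson
\cite{a-k}.

Some power of $L$ embeds $X$ in $\PP=\co\PP^\nu$. Treating residue classes of
$N$ separately, and absorbing a fixed power of $L$ into $L_0$, we can assume
that $L=\OO(1)|_X$ and that $L_0^{-1}$ is globally generated. The sheaf $\F$ of
sections of $L_0$ is then a subbundle of some $\OO_X^l$, and its metric is
equivalent to the induced one.

The metric of $L$ extends to a positively curved metric on $\OO(1)$, which I
also call $L$. To see this, let $\psi_a$ be local extensions of its weight
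relative to the Fubini--Study metric, with
$\omega_{\mathrm{FS}}+i\partial\db\psi_a>0$, and let $\sum\chi_a^2=1$ near $X$.
The function $t\log\sum\chi_a^2e^{\psi_a/t}$ has the right values on $X$. Its
Levi form at points of $X$ is at least
$\sum\chi_a^2\,i\partial\db\psi_a-4t\sum i\partial\chi_a\wedge\db\chi_a$. For
small $t$ this gives an extension near $X$. Now take a regularized maximum with
$A+\frac1{2k}\log\sum|P_i|^2_{\mathrm{FS}}$, where the $P_i$ are equations of
$X$ of degree $k$ and $A$ is large.

Let $B(x,t)$ denote a Fubini--Study ball. I will use Lelong's inequalities
\cite[Ch.~III]{dem}. If $Y\subset\PP$ is a variety with the dimension and
degree of $X$, if $y\in Y$ and $t\leq1$, and if $u$ is holomorphic on
$Y\cap B(y,t)$, then
\begin{equation}
\vol[Y\cap B(y,t)]\leq Ct^{2n},\qquad
|u(y)|^2\leq Ct^{-2n}\int_{Y\cap B(y,t)}|u|^2 ,
\label{lelong}
\end{equation}
with $C$ independent of $Y$.

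\begin{proposition}\label{resolution}
There is a finite resolution
$\cdots\xrightarrow{d}E_1\xrightarrow{d}E_0\xrightarrow{\eps}\F\to0$ by vector
bundles on $\PP$, with metrics $|\cdot|_r$ depending continuously on
$r\in(0,1]$, such that the following hold uniformly in $r$ and $x\in\PP$. Write
$\Z_0=\F$, and $\Z_j=d(E_j)$ for $j\geq1$.
\begin{enumerate}
\item[(a)] Over $B(x,r)$ there are holomorphic frames in which the metrics,
their inverses, and $d$ have derivatives of order $k$ bounded by $Cr^{-k}$, for
$0\leq k\leq2$. Also $|\eps v|\leq C|v|_r$.
\item[(b)] For each $\rho\in(0,1]$ there are $\rho'>0$ and $C$ such that any
bounded section $u$ of $\Z_j$ over $B(x,\rho r)$ lifts, over $B(x,\rho'r)$, to
a section $v$ of $E_j$ with $\sup|v|_r\leq C\sup|u|$.
\item[(c)] If $\dist(x,X)\geq r$, then $(d+d^*)^2\geq c$ on the fiber of
$\bigoplus E_j$ at $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
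\emph{A compact family.} Consider reduced schemes of pure dimension $n$ with a
finite map to $\PP$ and a given Hilbert polynomial. These form a proper
algebraic stack \cite[Thm.~0.4]{a-k}, onto which some projective scheme
surjects \cite{ols}. Pass to a relative Quot scheme, and then to resolutions of
its reduced components. We obtain a smooth projective $S$, a flat proper family
$\X\to S$ with reduced fibers of pure dimension $n$, a finite map
$\pi:\X\to\PP\times S$, and a subsheaf $\G\subset\OO_\X^l$ with $S$-flat
quotient. For every $g\in\mathrm{GL}_{\nu+1}$, the triple
$(X,g|_X,\F\subset\OO_X^l)$ is isomorphic to some fiber
$(X_s,\pi_s,\G_s\subset\OO_{X_s}^l)$. Fix $m$ such that all the sheaves
$\pi_{s*}\G_s$ are $m$-regular.

\step{The resolution.} Starting from $\Z_0=\F$, put
\[
V_j=H^0(\Z_j(m+j)),\qquad E_j=V_j\otimes\OO(-m-j),\qquad
\Z_{j+1}=\ker(E_j\to\Z_j).
\]
By induction $\Z_j$ is $(m+j)$-regular, so $E_j\to\Z_j$ is onto
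\cite[\S1.8]{laz}. This is the sheafified minimal resolution of
$\bigoplus_{k\geq m}H^0(\F(k))$, so it has length at most $\nu+1$. If $W$ is
the space of linear forms, then $V_j\subset V_0\otimes W^{\otimes j}$, and $d$
is contraction in the last factor. By cohomology and base change, the same
construction applied to $\pi_*\G$ gives vector bundles $\mathcal V_j$ on $S$,
and a resolution on $\PP\times S$ which restricts on each fiber to the
corresponding resolution $E_s$ of $\pi_{s*}\G_s$. Fix Hermitian metrics on the
$\mathcal V_j$.

\step{The metrics.} Regard $v\in V_0$ as a homogeneous $\co^l$-valued function
on the cone over $X$, and set
\[
\norm v_g^2=\int_X|v(z)|^2\,|gz|^{-2m}\,(g^*\omega_{\mathrm{FS}})^n .
\]
Give $W$ the norm dual to $|gz|$, and $V_j$ the tensor product norm. By
\eqref{lelong} for $gX$, the norm $\norm v_g$ is uniformly equivalent to the
supremum norm over the corresponding fiber $X_s$. The latter is a continuous
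norm on $\mathcal V_0$, because $\X\to S$ is proper and open with reduced
fibers. Since $S$ is compact, the norms $\norm\cdot_g$ on $V_j$ are uniformly
equivalent to the fixed metrics of $\mathcal V_j$.

For $x=[\xi]$ with $|\xi|=1$, let $g_{x,r}$ fix $\xi$ and multiply $\xi^\perp$
by $1/r$. For $\rho\leq1$,
\begin{equation}
B(x,\rho/2)\subset g_{x,r}B(x,\rho r)\subset B(x,\rho).
\label{balls}
\end{equation}
Define $|v\otimes\xi^{\otimes(m+j)}|_r=\norm v_{g_{x,r}}$.

Write the points of $B(x,r)$ as $y=[\xi+r\zeta]$, with $\zeta\perp\xi$ and
$|\zeta|\leq2$, and trivialize $\OO(-1)$ by $\xi+r\zeta$. If
$g_{x,r}z=a\xi+b$ with $b\perp\xi$, then
\[
|g_{y,r}z|^2=\frac{|a+r^2\langle b,\zeta\rangle|^2+|b-a\zeta|^2+r^2|b\wedge\zeta|^2}
{1+r^2|\zeta|^2}.
\]
This Hermitian form in $(a,b)$ is smooth in $(r,\zeta)$ and positive definite,
even at $r=0$. Consequently the integrands defining $\norm v^2_{g_{y,r}}$ and
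$\norm v^2_{g_{x,r}}$ differ by a fixed smooth positive factor, which depends
on $(r,\zeta)$ and on a point and tangent plane of $g_{x,r}X$. These variables
range over a compact set. This gives the bounds in (a) for the metrics, in a
$\norm\cdot_{g_{x,r}}$-orthonormal basis. In the same frame $d$ is contraction
with $g_{x,r}(\xi+r\zeta)=\xi+\zeta$, and $\eps$ is bounded by the comparison
with the supremum norm. This proves (a).

It also shows that $g_{x,r}$ identifies $(E,|\cdot|_r)$ over $B(x,r)$ with some
$E_s$, with uniformly equivalent metrics. Because $\X\to S$ is open, the pairs
$(x,s)$ for which $\pi_s(X_s)$ misses $B(x,\frac12)$ form a compact set. The
complex is pointwise exact there, and (c) follows from \eqref{balls}.

\step{Division.} By \eqref{balls} and compactness, (b) reduces to the following
claim. Given $(x_0,s_0)$ and a neighborhood $\Omega$ of $x_0$, there is a
smaller neighborhood on which bounded sections of $\Z_{j,s}$ over $\Omega$ lift
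to $E_{j,s}$, with a bound that is uniform for $s$ near $s_0$.

I use Douady's privileged neighborhoods \cite[\S7]{dou}. Let $d_s$ be a
holomorphic family of finite complexes of free sheaves near a point, with
$d_{s_0}$ exact in positive degrees. Douady's theorem gives arbitrarily small
polycylinders $K$ around the point such that, on the sections continuous on $K$
and holomorphic inside, there is a bounded $h$ with $d_{s_0}h+hd_{s_0}=1$ in
positive degrees. For $s$ near $s_0$, the operator $a=d_sh+hd_s$ has a
uniformly bounded inverse in positive degrees. For $v$ of positive degree,
$v=d_sa^{-1}hv+a^{-1}hd_sv$. Thus $u=d_sv$ has the uniformly bounded preimage
$a^{-1}hu$. By Cartan's Theorem~B, this applies to every section $u$ of the
image sheaf near $K$. This proves the claim for $j\geq1$.

For $j=0$ we may suppose that $x_0\in\pi_{s_0}(X_{s_0})$. Choose coordinates
and a polydisc $D\times D'\Subset\Omega$ around $x_0$, with $D\subset\co^n$,
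such that $\pi_s(X_s)$ misses $\bar D\times\partial D'$ for $s$ in a
neighborhood $S'$ of $s_0$. The projection
\[
p:\pi^{-1}(D\times D'\times S')\to D\times S'
\]
is a finite branched covering of a manifold. Summation over its fibers, with
multiplicities, is a holomorphic trace $\tau$. After shrinking $D$ and $S'$,
choose bounded generators $h_1,\dots,h_k$ of $p_*\OO_\X$, and a finite free
resolution $F$ of $p_*\G$. By flatness, $F$ restricts to a resolution over each
$D\times\{s\}$.

The map $u\mapsto(\tau(h_iu))_i$, from $p_*\G$ to $\OO^{kl}$, remains injective
over each $D\times\{s\}$. Indeed, the $h_i$ span the functions on every fiber
of $p$, so a section in the kernel vanishes pointwise, and $X_s$ is reduced.
Also $|\tau(h_iu)|\leq C\sup|u|$. Apply the previous argument to the complexes
$\cdots\to F_1\to F_0\to\OO^{kl}$ on $D$. Over a smaller polydisc it writes
$u=\sum a_iu_i$ with $|a_i|\leq C\sup|u|$, where the $u_i$ are the images of
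the basis of $F_0$. These finitely many sections of $\pi_*\G$ lift to $E_0$
near $(x_0,s_0)$, which proves the claim.
\end{proof}

By (a), the curvature of $E_j$ is $O(r^{-2})$. So there is an $R_0$ such that,
for $R_0N^{-1/2}\leq r\leq1$, the curvature of
$E_j\otimes L^N\otimes K_\PP^{-1}$ is at least $\frac N2\omega$ in the sense of
Nakano. By H\"ormander's theorem \cite[Ch.~VIII]{dem}, a $\db$-closed
$(0,q)$-form $\beta$ with values in $E_j\otimes L^N$, $q\geq1$, can then be
written as
\begin{equation}
\beta=\db v,\qquad\norm v\leq CN^{-1/2}\norm\beta .
\label{horm}
\end{equation}
This holds on $\PP$ and on any Stein open subset.

Now fix $R\geq R_0$ and take $r=RN^{-1/2}$. On a ball of radius $r$, $L^N$ has
a holomorphic frame whose norm is bounded above and below in terms of $R$. So
(b) also holds after tensoring with $L^N$. Let $\{x_\alpha\}$ be a maximal
$\eta r$-separated subset of $\PP$, and let $\U(\rho)=\{B(x_\alpha,\rho r)\}$.
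The norm of a \v Cech cochain will be the $\ell^2$ sum of the supremum norms of
its components.

\begin{lemma}\label{cech}
Given $j,q\geq0$ and $\rho\in(0,1]$, there is a $\rho'>0$ such that the
following holds uniformly in $N$, for each fixed $\eta\leq\rho'/2$. Any
$q$-cocycle $u$ of $\Z_j\otimes L^N$ on $\U(\rho)$ lifts, on $\U(\rho')$, to a
cocycle of $E_j\otimes L^N$ of norm at most $C\norm u$. If $q\geq1$, then on
$\U(\rho')$ it is the coboundary of a cochain of norm at most $C\norm u$.
\end{lemma}
\begin{proof}
First, let $u$ be a $q$-cocycle of $\db$-closed forms with values in
$E_j\otimes L^N$, where $q\geq1$. I claim that it is the coboundary of a
$\db$-closed cochain, with a uniform $L^2$ bound. A partition of unity gives
$u=\delta b$, with $\norm b\leq C\norm u$ and
$\norm{\db b}\leq C\sqrt N\norm u$. If $q=1$, then $\db b$ is a global form,
and we subtract from $b$ the solution \eqref{horm}. If $q>1$, then by induction
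$\db b=\delta b'$ with $\db b'=0$. Intersections of our balls are Stein, so
$b'=\db b''$ by \eqref{horm}, and $b-\delta b''$ is the required cochain. For
holomorphic cochains, $L^2$ bounds give supremum bounds after shrinking the
cover.

Now use descending induction on $j$, beginning where $\Z_j=0$. By (b), after
shrinking, $u$ lifts to a bounded cochain $b$ of $E_j\otimes L^N$. Then
$\delta b$ is a $(q+1)$-cocycle of $\Z_{j+1}\otimes L^N$. After shrinking again
it equals $\delta a$, with $a$ a bounded cochain of that sheaf. The cocycle
$b-a$ lifts $u$. If $q\geq1$, it is a bounded coboundary by the first
paragraph, and hence so is $u$. None of the shrinking factors depends on
$\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
Take $U_\alpha=X\cap B(x_\alpha,r)$, with $\eta$ small, and let $\Sigma$ be the
sum in the statement. By \eqref{lelong}, the cocycle $u_\beta-u_\alpha$ has
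squared norm at most $Cr^{-2n}\Sigma$ on $\U(\frac12)$. Lemma~\ref{cech} writes
it as $b_\beta-b_\alpha$ on $\U(\rho')$, with the same bound for $b$. The
sections $u_\alpha-b_\alpha$ glue to some $s\in\HN$. By the volume bound,
$\norm{u-s}^2\leq2\Sigma+Cr^{2n}\norm b^2\leq C\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{GQindex}]
The kernel of $K_0(\AA)\to K^0(X)$ comes from $\bigoplus\A_N$, so for large $N$
the trace depends only on the class of $e$. We can therefore take $e$ to be a
smooth Hermitian $k\times k$ matrix function on $\PP$, which is a projection on
the $r_0$-neighborhood $U$ of $X$. Then $\tr_N\tilde e=n_+[T(2e-1)]$, where
$n_+$ counts positive eigenvalues.

Let $\E=\bigoplus E_j\otimes\co^k$, with grading $\gamma=(-1)^j$. Let $P$ be
the projection onto $\K=H^0(\PP,\E\otimes L^N)$ for the metric $|\cdot|_r$. In
the manner of the spectral localizer \cite{l-s}, put
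\[
A=\gamma(2e-1)+\sigma,\qquad\sigma=d+d^* .
\]
By (c), $A^2=(2e-1)^2+\sigma^2\geq c$ for $r\leq r_0$. By (a) and \eqref{horm},
$\norm{(1-P)AP}\leq C/(r\sqrt N)$. So if $R$ is large enough, $PAP$ is
uniformly invertible on $\K$ for $RN^{-1/2}\leq r\leq r_0$. Hence $n_+(PAP)$ is
constant on this interval. I compute it at both ends.

\step{At $r=RN^{-1/2}$.} Write $PAP=\gamma t+D$, with $t=P(2e-1)P$ and
$D=P\sigma P$. The operator $D$ is bounded. Lemma~\ref{cech} with $q=0$ shows
that its nonzero spectrum is bounded away from $0$, that its kernel lies in
degree $0$, and that
\[
J=r^{\nu-n}\eps:\ker D\to\HN\otimes\co^k
\]
has a bounded inverse. By \eqref{lelong}, $J$ is bounded.

By \eqref{horm}, $(1-P)fP=O(N^{-1/2})$ for smooth $f$. Thus $t$ asymptotically
commutes with $D$, and so with the projection $P_0$ onto $\ker D$. On the
complement of $\ker D$, the terms $\gamma t$ and $D$ asymptotically
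anticommute, so the first can be scaled to $0$ through invertible operators.
Since $D$ is odd, this gives
\[
n_+(PAP)=\dim\K^{\mathrm{odd}}+n_+(P_0tP_0).
\]
For $v\in\K$ of degree $0$, the sections $P(fv)-f(x_\alpha)v$ are holomorphic,
and their squared $L^2$ norms on the balls $B(x_\alpha,r)$ sum to
$O(N^{-1})\norm v^2$. Passing to supremum norms and restricting to $X$, we find
that $JP_0tP_0J^{-1}-T(2e-1)\to0$. Therefore $n_+(P_0tP_0)=\tr_N\tilde e$.

\step{At $r=r_0$.} Let $\E=\E^+\oplus\E^-$ be the splitting by the sign of $A$.
The Dolbeault operator of $\E\otimes L^N$ has kernel $\K$ and a spectral gap of
size $c\sqrt N$. Deleting its off-diagonal part changes it by $O(1)$. The small
eigenvalues of the resulting operator thus have a spectral projection within
$O(N^{-1/2})$ of $P$. That projection respects the splitting and the parity of
forms. Being close to $P$, it has even range. The dimension of the $\E^+$ part
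of this range is therefore the Dolbeault index of $\E^+\otimes L^N$, and it is
also $n_+(PAP)$. Combining the two computations with the Atiyah--Singer
theorem,
\begin{equation}
\tr_N\tilde e=\int_\PP\bigl(\ch\E^+-\ch\E^{\mathrm{odd}}\bigr)
\,\td T\PP\;e^{N\omega/2\pi}.
\label{as}
\end{equation}

To identify this, choose a continuous $\vartheta:\PP\to[0,\pi/2]$ which is $0$
near $X$ and $\pi/2$ outside a compact subset of $U$. Put
$\varrho(s)=\gamma\cos s+\sigma|\sigma|^{-1}\sin s$. Then $A$ is linearly
homotopic, through invertibles, to the value at $\lambda=0$ of the family of
involutions
\[
e\,\varrho[(1+\lambda)\vartheta]+(1-e)\,\varrho[\pi-(1-\lambda)\vartheta],
\qquad0\leq\lambda\leq1.
\]
At $\lambda=1$ this is $e\varrho(2\vartheta)-(1-e)\gamma$. The positive
eigenbundle of $\varrho(2\vartheta)$ is $E^{\mathrm{even}}$, glued by
$\sigma|\sigma|^{-1}$ to $E^{\mathrm{odd}}$ away from $X$. So
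$[\E^+]-[\E^{\mathrm{odd}}]$ is the image in $K^0(\PP)$ of $[e]\cdot[E]$.
Equations \eqref{bfm} and \eqref{as} now give the theorem.
\end{proof}

\section{Formal Deformation Quantization}
\label{deformation}
A star product on a symplectic manifold $M$ is a unital, associative product
$f*g=fg+\sum_{k\geq1}\hbar^kC_k(f,g)$ on $\C^\infty(M)[[\hbar]]$, with
bidifferential coefficients, that satisfies Eq.~\eqref{dirac}. Star products
are classified by a class $\theta_M=[\omega]/2\pi\hbar+\cdots$ in
$\hbar^{-1}H^2(M)[[\hbar]]$. Each has a canonical trace $\Tr$ on compactly
supported functions, and if $M$ is connected then every trace is a multiple of
this one. References are \cite{fed,n-t1,n-t2}; signs and normalizations are
those of \cite{haw}. I need the index theorem of Fedosov and Nest--Tsygan with
compact supports.

\begin{theorem}\label{Findex}
Let $\mathbf e=e+O(\hbar)$ be a $*$-idempotent matrix which equals a constant
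$e_\infty$ outside a compact subset of $M$. Then
\[
\Tr(\mathbf e-e_\infty)=\int_M(\ch e-\ch e_\infty)\,\hat A(TM)\,e^{\theta_M}.
\]
\end{theorem}

Away from the singularities, geometric quantization behaves as it does on a
manifold.

\begin{lemma}\label{regular}
There is a unique star product on $\Xr$ such that
\[
T(f)T(g)\sim\sum_kN^{-k}\,T[C_k(f,g)]
\]
in norm, whenever $f,g\in\C^\infty(X)$ and one of them has compact support in
$\Xr$. It depends only on the local data. If
$\omega=i\,g_{k\bar l}\,dz^k\wedge d\bar z^l$, then
$C_1(f,h)=-g^{k\bar l}\partial_kf\,\db_lh$. For $f$ with compact support in
$\Xr$, $\tr_NT(f)$ has an asymptotic expansion with leading term
$(N/2\pi)^n\int f\omega^n/n!$, and this expansion is a trace for $*$.
\end{lemma}
\begin{proof}
For compact manifolds this is known \cite[Thms.~4.1.1 and 7.4.1]{m-m1},
\cite{m-m3}. Near a regular point, choose coordinates and a frame with
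$\phi=|z|^2+O(|z|^3)$. For small $t$, the weight
\[
\log(1+|z|^2)+\chi(z/t)\,[\phi-\log(1+|z|^2)]
\]
defines a positively curved metric on $\OO(1)$ over $\co\PP^n$. So our data
agree, on some neighborhood $\Omega$, with data on a compact manifold. Mark the
latter with primes, and put $J=\Pi'1_\Omega\Pi$. For $f,g$ supported in a
compact $K\subset\Omega$, Corollary~\ref{local}(iii) gives
\[
J^*T'(f)J\approx T(f),\qquad J^*T'(f)T'(g)J\approx T(f)T(g).
\]
This transfers the expansion of the product. The expansion of the trace
transfers too, since $1_K(\Pi-\Pi')1_K$ is negligible and has rank $O(N^n)$.

By Corollary~\ref{local}(ii), $f\Pi g$ is negligible when the supports are
disjoint, so a partition of unity gives the general expansion. By
Corollary~\ref{local}(iv) its coefficients are unique. They therefore agree on
overlaps and define a star product on $\Xr$.
\end{proof}

I can now define the formal quantization of $X$ itself. Let $\hbar$ denote the
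sequence $N^{-1}$. Let $\AS\subset\AA$ consist of those $a$ that, for every
$k$, agree to $O(N^{-k})$ with some noncommutative polynomial in $\hbar$ and
the operators $T(f)$, $f\in\C^\infty(X)$. Put
\[
\Ah=\AS/\{\text{negligible sequences}\}.
\]
When $X$ is smooth, these are the algebras of \cite{haw}, and $\Ah$ is
$\C^\infty(X)[[\hbar]]$ with its star product.

In general, Corollary~\ref{local}(i) shows that each $a\in\AS$ has a smooth
symbol, and that $a=T[\Po(a)]+O(N^{-1})$. Any series in $\Ah$ whose terms have
orders tending to infinity converges; one truncates it at a slowly growing
index. So $\Ah$ is $\hbar$-adically complete and separated, and $\hbar$ is not
a zero divisor. In other words, $\Ah$ is a formal deformation of the algebra
$\Ah/\hbar$, which maps onto $\C^\infty(X)$. Two such algebras are
\emph{equivalent} if there is a $\co[[\hbar]]$-algebra isomorphism between them
that preserves $\Po$. No continuity is assumed.

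Given a polynomial $p$ as above, let $\iota(p)$ be the same expression
evaluated with the star product of $\Xr$. Then $pT(g)\sim T[\iota(p)*g]$ for
$g$ with compact support in $\Xr$. Taking $g$ to be a bump function, and using
Corollary~\ref{local}(iv), we see that
\begin{equation}
\norm{p}\leq CN^{-k}\quad\Longrightarrow\quad
\iota(p)=\hbar^kf_k+O(\hbar^{k+1}),\quad\sup|f_k|\leq C.
\label{bounded}
\end{equation}
Hence $\iota$ extends to a homomorphism $\Ah\to\C^\infty(\Xr)[[\hbar]]$ with
the same property.

\section{Singular Points}
\label{singular}
At a regular point, the quantization is modeled on the Weyl algebra of the
tangent space. At a singular point, the tangent space must be replaced by the
balanced tangent cone \cite{knu}.

Fix $x\in X$. Choose a local embedding $z=(z_1,\dots,z_\nu)$ centered at $x$,
and frames of $L$ and $L_0$ of norm $1$ at $x$, with $\phi=|z|^2+O(|z|^3)$.
Define
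\[
I_d=\{h\in\OO_{X,x}:|h|=O(|z|^d)\},\qquad
\Gamma=\bigoplus_{d\geq0}\Gamma_d,\qquad\Gamma_d=I_d/I_{>d}.
\]
I use the following results of Rees and of Lejeune-Jalabert and Teissier
\cite{ree,l-t}. The degrees that occur have a common denominator. The
filtration $I_d$ is cofinal with the powers of the maximal ideal
$\mathfrak m=I_1$. The ring $\Gamma$ is reduced, and is finite over $\co[z]$,
where $z_i$ stands for its class in $\Gamma_1$. Note that $\Gamma_0=\co$.

Suppose that the classes of germs $y_j\in I_{d_j}$, with $d_j\geq1$, generate
$\Gamma$. By cofinality the $y_j$ span $\mathfrak m/\mathfrak m^2$, so they
embed the germ of $X$. Moreover the filtration by weighted order induces $I_d$.
The rescaled varieties $X_N=\{(N^{d_j/2}y_j)_j\}$ thus belong to a flat family,
whose special fiber is the reduced cone $Y=\Spec\Gamma$. They converge to $Y$
as currents, and smoothly near every regular point of $Y$. For $h\in I_d$, the
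function $N^{d/2}h$ converges to the class of $h$ in $\Gamma_d$. The measures
$e^{-N\phi}(N\omega)^n/n!$ converge to
\[
\mu=e^{-|z|^2}(i\partial\db|z|^2)^n/n! .
\]

Give $\Gamma$ the inner product of $L^2(Y,\mu)$. The circle action makes
different degrees orthogonal. Let $Z_i$ be multiplication by $z_i$ on $\Gamma$,
and $Z_i^*$ its adjoint. Finally, put $f_i=\chi z_i\in\C^\infty(X)$ and
$a_i=\sqrt N\,T(f_i)$.

\begin{lemma}\label{model}
There are linear maps $\psi_N:\Gamma\to\HN$ such that, for all $u,v\in\Gamma$,
\[
\langle\psi_Nu,\psi_Nv\rangle\to\langle u,v\rangle,\quad
\norm{a_i\psi_Nu-\psi_NZ_iu}\to0,\quad
\norm{a_i^*\psi_Nu-\psi_NZ_i^*u}\to0.
\]
\end{lemma}
\begin{proof}
Choose a homogeneous basis $u_k$ of $\Gamma$, of degrees $e_k$, and germs $h_k$
representing it. Put $\psi_Nu_k=N^{(n+e_k)/2}\,\Pi(\chi_kh_k)$, where $\chi_k$
is a small cutoff. By Eq.~\eqref{peak}, the projection can be ignored.

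Let $s_N\in\HN$ be any bounded sequence, and regard $\hat s_N=N^{-n/2}s_N$ as a
function on $X_N$. By \eqref{lelong} these functions are locally uniformly
bounded. A subsequence converges on $Y_{\mathrm{reg}}$ to a holomorphic
$s\in L^2(\mu)$. Along it,
\begin{equation}
\langle\psi_Nu,s_N\rangle\to\langle u,s\rangle,\quad
\langle a_i\psi_Nu,s_N\rangle\to\langle z_iu,s\rangle,\quad
\langle a_i^*\psi_Nu,s_N\rangle\to\langle\bar z_iu,s\rangle .
\label{weak}
\end{equation}
Indeed, $\psi_Nu$ has Gaussian tails, and a small neighborhood of the singular
set of $Y$ has small measure on any bounded region. Taking $s_N=\psi_Nv$ gives
the first assertion. The other two follow from \eqref{weak}, once we know that
every such $s$ lies in the closure of $\Gamma$.

For this I need a uniform Schwarz lemma. A generic linear projection $w$ makes
the germ of $X$ a branched cover of $\co^n$, with $|w|\asymp|z|$. In rescaled
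coordinates, let $h$ be holomorphic and bounded by $1$ over $|w|<1$, with germ
in $I_d$. The $k$'th elementary symmetric function of its values on the fibers
is holomorphic, bounded, and vanishes to order at least $kd$. It is therefore
at most $C|w|^{kd}$. Hence $|h|\leq C|z|^d$, with $C$ independent of $N$.

Now fix $d$, and write
\[
\hat s_N=\sum_{e_k<d}c_{k,N}\,N^{e_k/2}h_k+s_N',\qquad s_N'\in I_d .
\]
If the coefficients are bounded, then a subsequence gives $s=\sum c_ku_k+s'$,
with $s'=O(|z|^d)$ near the vertex. Such an $s'$ has no homogeneous components
of degree less than $d$. If the coefficients were unbounded, dividing by the
largest would give $0=\sum c_ku_k+s'$ with some $c_k\neq0$, which is impossible
for the same reason. So every homogeneous component of $s$ belongs to $\Gamma$,
and $s$ is the orthogonal sum of these components.
\end{proof}

\begin{lemma}\label{ccr}
If $G=\sum_i[Z_i^*,Z_i]$ commutes with every $Z_j$, then $X$ is smooth at $x$.
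\end{lemma}
\begin{proof}
For $u\in\Gamma_d$, scaling shows that $\int|z|^2|u|^2\mu=(n+d)\norm u^2$. So
$\sum Z_i^*Z_i=n+d$ on $\Gamma_d$.

The operator $G$ is symmetric and preserves degree. Decompose $\Gamma$
according to the eigenvalue of $G$ and the degree modulo $1$. Each summand is
invariant under the $Z_j$ and $Z_j^*$. Consider a nonzero summand $\Gamma'$,
with eigenvalue $\lambda$ and lowest degree $d_0$. On $\Gamma'_d$ we have
$\sum Z_iZ_i^*=n+d-\lambda$. This vanishes in the lowest degree, so
$\lambda=n+d_0$.

Let $m_k=\dim\Gamma'_{d_0+k}$. The trace of $\sum Z_iZ_i^*$ in one degree
equals the trace of $\sum Z_i^*Z_i$ in the degree below, so
\[
(k+1)\,m_{k+1}=(\lambda+k)\,m_k .
\]
Thus $m_k\asymp k^{\lambda-1}$. But $m_k=O(k^{n-1})$, because $\dim Y=n$. Hence
$d_0=0$ and $\lambda=n$.

Every summand therefore contains $\Gamma_0=\co$, so there is only one. We get
$\dim\Gamma_1=n$, and $\sum Z_iZ_i^*=k$ on $\Gamma_k$. The latter shows that
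$\Gamma_1$ generates $\Gamma$. So $\Gamma$ has $n$ generators, and they embed
the $n$-dimensional germ of $X$ in $\co^n$.
\end{proof}

\begin{theorem}\label{obstruction}
Let $x$ be a singular point. Let $Q_N:\C^\infty(X)\to\A_N$ be any maps with
$Q(f)-T(f)=o(N^{-1/2})$ and $[Q(f),Q(g)]=O(N^{-1})$ for all $f,g$. Then
\[
\liminf_{N\to\infty}\,N^{3/2}\max_j\Bigl\lVert\sum_i
\bigl[[Q(\bar f_i),Q(f_i)],Q(f_j)\bigr]\Bigr\rVert>0 .
\]
\end{theorem}
\begin{proof}
The operators $b_i=\sqrt N\,Q(f_i)$ and $b_i'=\sqrt N\,Q(\bar f_i)$ differ from
$a_i$ and $a_i^*$ by $o(1)$. So Lemma~\ref{model} applies to them and to their
adjoints. Put $G_N=\sum[b_i',b_i]$. Moving one factor to each side of the inner
product gives $\langle G_N\psi_Nu,\psi_Nv\rangle\to\langle Gu,v\rangle$. Since
$G_N$ is bounded,
\[
\langle[G_N,b_j]\psi_Nu,\psi_Nv\rangle
=\langle G_Nb_j\psi_Nu,\psi_Nv\rangle-\langle G_N\psi_Nu,b_j^*\psi_Nv\rangle
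\to\langle[G,Z_j]u,v\rangle .
\]
By Lemma~\ref{ccr}, this limit is nonzero for some $j$, $u$ and $v$.
\end{proof}

The exponent is exact. By Eq.~\eqref{gap}, $\Pi$ is a sum of operators of norm
$O(e^{-ck})$ that move supports by $O(kN^{-1/2})$. Each commutator of such an
operator with a smooth function gains a factor $O(kN^{-1/2})$. So
$[\Pi,f]=O(N^{-1/2})$ and $[[\Pi,f],g]=O(N^{-1})$. Since
$T(f)T(g)-T(fg)=\Pi[\Pi,f][\Pi,g]$, all double commutators of Toeplitz
operators with smooth symbols are $O(N^{-3/2})$.

Dirac's rule also fails at $x$. Poisson brackets of smooth functions are
bounded, so they have Toeplitz operators, and $-i\sum\{\bar f_i,f_i\}$ tends to
$n$ at $x$. If Eq.~\eqref{dirac} held in norm for $T$, we would get $G=n$,
contradicting Lemma~\ref{ccr}.

\section{Comparison}
\label{comparison}
To attach a class to $\Ah$, I use its trace. Since $\dim\HN=O(N^n)$, the trace
$\tr_N$ is defined on $\Ah$ up to negligible sequences. By the Riesz
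projection, every idempotent matrix $\mathbf e$ over $\Ah$ is represented by an
idempotent over $\AS$. Every smooth idempotent $e$ on $X$ occurs as
$\Po(\mathbf e)$; with $a=T(e)$, take
\begin{equation}
\mathbf e=\tfrac12+(a-\tfrac12)\,[1+4(a^2-a)]^{-1/2}.
\label{lift}
\end{equation}
By Theorem~\ref{GQindex} there is thus a unique
$\Theta\in H_{\mathrm{even}}(X;\R)[\hbar^{-1}]$ with
$\tr_N\mathbf e\sim\langle\ch e,\Theta\rangle$ for all $\mathbf e$. Define
$\theta$ to be the component of $\Theta$ of degree $2n-2$.

\begin{theorem}\label{main}
Let $\Ah$ be the formal deformation derived from the geometric quantization of
a variety $X$, with arbitrary singularities.
\begin{enumerate}
\item[(i)] Its class is
\[
\theta=\Bigl(\frac{[\omega]}{2\pi\hbar}+c_1(L_0)\Bigr)\cap[X]+\Td_{n-1}X .
\]
Over $\Xr$ this is Poincar\'e dual to the classifying class of the star
product, which is $[\omega]/2\pi\hbar+c_1(L_0)+\frac12c_1(T\Xr)$.
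\item[(ii)] For fixed $X$ and $L$, the deformations given by Hermitian line
bundles $L_0$ and $L_0'$ are equivalent if and only if $c_1(L_0)=c_1(L_0')$ in
$H^2(X;\R)$. If $X$ is irreducible, this holds if and only if $\theta=\theta'$.
\item[(iii)] The algebra $\Ah/\hbar$ is commutative if and only if $X$ is
smooth. More generally, if $X$ is singular, then no map $Q$ on $\C^\infty(X)$
with $Q(f)=T(f)+o(\hbar^{1/2})$ takes its values in a space of bounded
sequences that is closed under $\hbar^{-1}[\,\cdot\,,\cdot\,]$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Part} (i). The formula for $\theta$ is the degree $2n-2$ part of
Theorem~\ref{GQindex}. For the rest I follow the comparison in \cite{haw}. Let
$M$ be a component of $\Xr$. By Lemma~\ref{regular} and the uniqueness of
traces, $\tr_NT(f)\sim\beta\Tr f$ for $f$ with compact support in $M$, where
$\beta\in1+\hbar\co[[\hbar]]$.

Let $e$ be a smooth idempotent on $X$, equal to a constant $e_\infty$ outside a
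compact subset of $M$. Formula \eqref{lift}, evaluated with $*$, gives a formal
idempotent $\mathbf e$ with the same property. Then
$e_\infty+T(\mathbf e-e_\infty)$ is an idempotent over $\Ah$. Theorems
\ref{GQindex} and \ref{Findex} give
\[
\beta\int_M(\ch e-\ch e_\infty)\,\hat A(TM)\,e^{\theta_M}
=\int_M(\ch e-\ch e_\infty)\,\td TM\;e^{c_1(L_0)+\omega/2\pi\hbar}.
\]
These Chern characters span the even, compactly supported cohomology of $M$.
By Poincar\'e duality and the relation $\td=e^{c_1/2}\hat A$,
\[
\beta\,e^{\theta_M}=e^{[\omega]/2\pi\hbar+c_1(L_0)+c_1(TM)/2}.
\]
Degree $0$ gives $\beta=1$, and degree $2$ gives $\theta_M$.

\step{Part} (ii), \emph{sufficiency.} Let $\Lambda=L_0'\otimes L_0^{-1}$, and
suppose that $c_1(\Lambda)$ is torsion. Some flat unitary line bundle has the
same integral Chern class. It is therefore enough to treat two cases: $\Lambda$
is flat unitary, or $\Lambda$ is topologically trivial.

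In the flat case the two sets of data are locally isomorphic. Let $p$ be a
polynomial in $\hbar$ and Toeplitz operators, and $p'$ its primed counterpart.
Take a fine partition of unity $\chi_b$, and cutoffs $\tilde\chi_b$ equal to
$1$ near their supports. By Corollary~\ref{local}(ii) and (iii),
\[
p\chi_b\approx\tilde\chi_b\,p\,\chi_b\approx\tilde\chi_b\,p'\chi_b .
\]
So $p=O(N^{-k})$ if and only if $p'=O(N^{-k})$, and $T(f)\mapsto T'(f)$ extends
to an equivalence.

In the other case, choose a smooth unit section $v$ of $\Lambda$ and put
$V=\Pi'v\Pi$. By Corollary~\ref{local}(i), both $V^*V$ and $VV^*$ are
$1+O(N^{-1})$, and $V^*T'(f)V-T(f)\to0$. I claim that for $k\geq0$,
\[
V^*T'(g_1)\cdots T'(g_k)V=\Pi v^{-1}\Pi'g_1\Pi'\cdots g_k\Pi'v\Pi\in\AS .
\]
Split $v$ by a partition of unity and insert cutoffs. We can then suppose that
all the multipliers are supported in a small open set, on which $\Lambda$ has a
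holomorphic frame. Extend the squared norm of this frame to a positive
$w\in\C^\infty(X)$. Locally, $L_0'$ is $L_0$ with its metric multiplied by $w$.
The orthogonal projection for that metric is $T(w)^{-1}\Pi w$, and by
Corollary~\ref{local}(iii) we may substitute this for each $\Pi'$. The result
is a product of Toeplitz operators and copies of $T(w)^{-1}$. This inverse lies
in $\AS$ by a Neumann series, which proves the claim.

For large $N$, the operator $V(V^*V)^{-1/2}=(VV^*)^{-1/2}V$ is unitary. By the
claim and the binomial series, it conjugates the primed algebra into $\AS$ and
preserves symbols. By symmetry this conjugation is onto, so it gives an
equivalence.

\step{Part} (ii), \emph{necessity.} Let $\Phi$ be an equivalence, and write
\[
\iota'\Phi[T(f)]=f+\hbar D_1f+\hbar^2D_2f+\cdots .
\]
Since $\Phi[T(f)]-T'(f)$ has symbol $0$, it is $O(N^{-1})$. By
\eqref{bounded}, $D_1f$ is a bounded function on $\Xr$ for every
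$f\in\C^\infty(X)$.

Apply $\iota'\Phi$ to the expansion in Lemma~\ref{regular}. As $C_1=C_1'$, the
first order terms give $D_1(fg)=fD_1g+gD_1f$ whenever $g$ has compact support
in $\Xr$. So $D_1$ is a smooth complex vector field $\xi$ on $\Xr$. Applying it
to functions that embed $\PP$ in a Euclidean space shows that $\xi$ is bounded.
Write $C_k^-(f,g)=C_k(f,g)-C_k(g,f)$. The second order terms of the commutator
give
\[
C_2'^{\,-}-C_2^-=\mathcal L_\xi C_1^- ,
\]
where $\mathcal L$ is the Lie derivative.

Locally there is also an explicit map from $*'$ to $*$. The Toeplitz operators
for the weighted metric are $T(w)^{-1}T(wf)$, and
\[
\iota\bigl[T(w)^{-1}T(wf)\bigr]=f+\hbar\,\zeta f+\cdots,\qquad
\zeta=g^{k\bar l}(\partial_k\log w)\,\db_l .
\]
The same calculation gives $C_2^--C_2'^{\,-}=\mathcal L_\zeta C_1^-$. So
$\xi+\zeta$ preserves the Poisson bracket, and hence $\omega$. Now
$\mathcal L_\zeta\omega=i\partial\db\log w=-\kappa$, where $\kappa$ is the
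curvature of $\Lambda$. We conclude that on $\Xr$,
\[
\kappa=d\alpha,\qquad\text{with }\alpha=\omega(\xi,\cdot\,)\text{ bounded}.
\]

Pull this back to a projective resolution $\tilde X\to X$. The form $\alpha$
remains bounded, and it is smooth outside an analytic subset. That subset can
be removed by cutoffs whose differentials tend to $0$ in $L^1$. So
$\kappa=d\alpha$ as currents on $\tilde X$, and $c_1(\Lambda)$ vanishes in
$H^2(\tilde X;\R)$. Every curve in $X$ is the image of a curve in $\tilde X$,
so $\Lambda$ is numerically trivial. On a projective scheme, some power of a
numerically trivial line bundle is algebraically equivalent to zero
\cite[Thm.~9.6.3]{kle}. Therefore $c_1(\Lambda)=0$ in $H^2(X;\R)$.

Equal Chern classes clearly give $\theta=\theta'$. Conversely, suppose that $X$
is irreducible and $\theta=\theta'$, that is, $c_1(\Lambda)\cap[X]=0$. Then
$\Lambda\cdot L^{n-1}=0$, and $\Lambda^2\cdot L^{n-2}=0$ if $n\geq2$. By the
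Hodge index theorem, in the form given in \cite[Thm.~9.6.3]{kle}, $\Lambda$ is
numerically trivial, and we conclude as before.

\step{Part} (iii). A map $Q$ of the kind described would have commutators
$O(N^{-1})$ and double commutators $O(N^{-2})$. This contradicts
Theorem~\ref{obstruction}. If $\Ah/\hbar$ is commutative, then $\AS$ is closed
under $\hbar^{-1}[\,\cdot\,,\cdot\,]$, so $X$ must be smooth. If $X$ is smooth,
then $\Ah/\hbar=\C^\infty(X)$.
\end{proof}

For an irreducible singular curve of arithmetic genus $p_a$, the class is the
number $\hbar^{-1}\deg L+\deg L_0+1-p_a$. The star product on $\Xr$ retains
none of this, since $H^2(\Xr)=0$. For two lines meeting at a point, compare the
trivial $L_0$ with one of bidegree $(1,-1)$. Both the classes over $\Xr$ and
the traces of all idempotents agree, and yet the two deformations are
inequivalent.

If $X$ is a local complete intersection, it has a virtual tangent bundle $TX$,
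and $\Td X=\td TX\cap[X]$ \cite{bfm}. In this case the formulas of \cite{haw}
hold unchanged.

\begin{corollary}
Let $X$ be a local complete intersection, with $L$ fixed. The cohomology class
\[
\theta_X=\frac{[\omega]}{2\pi\hbar}+c_1(L_0)+\tfrac12c_1(TX)
\]
classifies the deformations $\Ah$ up to equivalence. For every idempotent
matrix $\mathbf e$ over $\Ah$,
\[
\tr_N\mathbf e\sim\int_X\ch\Po(\mathbf e)\,\hat A(TX)\,e^{\theta_X}.
\]
\end{corollary}

\begin{thebibliography}{99}
\newcommand{\aF}{\textsc}
\newcommand{\bF}{\textbf}
\newcommand{\tF}{\emph}

\bibitem{a-k}
\aF{Alexeev, V., Knutson, A.}: \tF{Complete moduli spaces of branchvarieties}.
J.\ Reine Angew.\ Math.\ \textbf{639} (2010), pp.~39--71.

\bibitem{bfm}
\aF{Baum, P., Fulton, W., MacPherson, R.}: \tF{Riemann--Roch for singular
varieties}. Publ.\ Math.\ IH\'ES \textbf{45} (1975), pp.~101--145.

\bibitem{bms}
\aF{Bordemann, M., Meinrenken, E., Schlichenmaier, M.}: \tF{Toeplitz
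quantization of K\"ahler manifolds and $gl(N)$, $N\to\infty$ limits}. Comm.\
Math.\ Phys.\ \textbf{165} (1994), pp.~281--296.

\bibitem{b-d}
\aF{Bruce, C., Dor-On, A.}: \tF{A proof of the Arveson--Douglas conjecture}.
E-print, arXiv:2611.37464.

\bibitem{dem}
\aF{Demailly, J.-P.}: \bF{Complex analytic and differential geometry.}
Grenoble: Institut Fourier, 2012.

\bibitem{dft1}
\aF{Ding, L., Fang, X., Tang, X.}: \tF{The homogeneous Arveson--Douglas
theorem}. E-print, arXiv:2611.41335.

\bibitem{dft2}
\aF{Ding, L., Fang, X., Tang, X.}: \tF{Essential normality and Schatten
estimates for polynomial submodules of the Drury--Arveson shift}. E-print,
arXiv:2612.05981.

\bibitem{dou}
\aF{Douady, A.}: \tF{Le probl\`eme des modules pour les sous-espaces
analytiques compacts d'un espace analytique donn\'e}. Ann.\ Inst.\ Fourier
\textbf{16} (1966), pp.~1--95.

\bibitem{dty}
\aF{Douglas, R.\ G., Tang, X., Yu, G.}: \tF{An analytic Grothendieck Riemann
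Roch theorem}. Adv.\ Math.\ \textbf{294} (2016), pp.~307--331.

\bibitem{fed}
\aF{Fedosov, B.\ V.}: \bF{Deformation quantization and index theory.} Berlin:
Akademie Verlag, 1996.

\bibitem{fin}
\aF{Finski, S.}: \tF{Bernstein--Markov measures and Toeplitz theory}. E-print,
arXiv:2506.01610.

\bibitem{gui}
\aF{Guillemin, V.}: \tF{Star products on compact pre-quantizable symplectic
manifolds}. Lett.\ Math.\ Phys.\ \textbf{35} (1995), pp.~85--89.

\bibitem{haw}
\aF{Hawkins, E.}: \tF{The correspondence between geometric quantization and
formal deformation quantization}. E-print, math.QA/9811049.

\bibitem{hor}
\aF{H\"ormander, L.}: \bF{An introduction to complex analysis in several
variables.} Third edition. Amsterdam: North-Holland, 1990.

\bibitem{h-m}
\aF{Hsiao, C.-Y., Marinescu, G.}: \tF{Berezin--Toeplitz quantization for lower
energy forms}. Comm.\ Partial Differential Equations \textbf{42} (2017),
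pp.~895--942.

\bibitem{ilmm}
\aF{Ioos, L., Lu, W., Ma, X., Marinescu, G.}: \tF{Berezin--Toeplitz
quantization of non-compact manifolds}. E-print, arXiv:2605.19079.

\bibitem{k-s}
\aF{Karabegov, A.\ V., Schlichenmaier, M.}: \tF{Identification of
Berezin--Toeplitz deformation quantization}. J.\ Reine Angew.\ Math.\
\textbf{540} (2001), pp.~49--76.

\bibitem{kle}
\aF{Kleiman, S.\ L.}: \tF{The Picard scheme}. In: Fundamental algebraic
geometry. Math.\ Surveys Monogr., 123. Providence: AMS, 2005.

\bibitem{knu}
\aF{Knutson, A.}: \tF{Balanced normal cones and Fulton--MacPherson's
intersection theory}. Pure Appl.\ Math.\ Q.\ \textbf{2} (2006), pp.~1103--1130.

\bibitem{laz}
\aF{Lazarsfeld, R.}: \bF{Positivity in algebraic geometry I.} Berlin:
Springer, 2004.

\bibitem{l-t}
\aF{Lejeune-Jalabert, M., Teissier, B.}: \tF{Cl\^oture int\'egrale des id\'eaux
et \'equisingularit\'e}. Ann.\ Fac.\ Sci.\ Toulouse Math.\ \textbf{17} (2008),
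pp.~781--859.

\bibitem{l-s}
\aF{Loring, T., Schulz-Baldes, H.}: \tF{The spectral localizer for even index
pairings}. J.\ Noncommut.\ Geom.\ \textbf{14} (2020), pp.~1--23.

\bibitem{m-m1}
\aF{Ma, X., Marinescu, G.}: \bF{Holomorphic Morse inequalities and Bergman
kernels.} Progr.\ Math., 254. Basel: Birkh\"auser, 2007.

\bibitem{m-m2}
\aF{Ma, X., Marinescu, G.}: \tF{Toeplitz operators on symplectic manifolds}.
J.\ Geom.\ Anal.\ \textbf{18} (2008), pp.~565--611.

\bibitem{m-m3}
\aF{Ma, X., Marinescu, G.}: \tF{Berezin--Toeplitz quantization on K\"ahler
manifolds}. J.\ Reine Angew.\ Math.\ \textbf{662} (2012), pp.~1--56.

\bibitem{n-t1}
\aF{Nest, R., Tsygan, B.}: \tF{Algebraic index theorem}. Comm.\ Math.\ Phys.\
\textbf{172} (1995), pp.~223--262.

\bibitem{n-t2}
\aF{Nest, R., Tsygan, B.}: \tF{Algebraic index theorem for families}. Adv.\
Math.\ \textbf{113} (1995), pp.~151--205.

\bibitem{ols}
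\aF{Olsson, M.}: \tF{On proper coverings of Artin stacks}. Adv.\ Math.\
\textbf{198} (2005), pp.~93--106.

\bibitem{ree}
\aF{Rees, D.}: \bF{Lectures on the asymptotic theory of ideals.} Cambridge:
Cambridge University Press, 1988.

\bibitem{sch}
\aF{Schlichenmaier, M.}: \tF{Singular projective varieties and quantization}.
E-print, math/0005288.

\end{thebibliography}
\end{document}
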